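\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{obs}[teo]{Remark}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On multiple recurrence for nilsystems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Host, Kra and Maass conjectured that a set of $s$-recurrence for $s$-step nilsystems is a set of $s$-recurrence for nilsystems of every step. We disprove this conjecture. For every $s\geq 30000$ we construct a set of integers that is a set of $s$-recurrence for all $s$-step nilsystems, but not for some $(s+2)$-step nilsystem. The method is to give each integer finitely many coordinates, defined by generalized polynomials, and to prescribe correlations between these coordinates that persist along arithmetic progressions. In particular, the higher order version of Katznelson's question has a negative answer already within the class of nilsystems.
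\end{abstract}

\maketitle

\section{Introduction}

Multiple recurrence is the dynamical form of van der Waerden's theorem. Furstenberg and Weiss \cite{FW} showed that, in a minimal system $(X,T)$, the set
\[
N^s(U)=\{n\in\N : U\cap T^{-n}U\cap\dots\cap T^{-sn}U\neq\emptyset\}
\]
is nonempty for every $s\geq1$ and every nonempty open set $U$. A set $R\subseteq\N$ that meets all the sets $N^s(U)$ is a set of $s$-recurrence for $(X,T)$. A basic problem is to find a small class of systems that detects this property.

For $s=1$ the natural candidates are the rotations, and whether they suffice is known as Katznelson's question \cite{Ka}. For general $s$ the candidates are the $s$-step nilsystems. Building on \cite{BHK}, Huang, Shao and Ye \cite{HSY} proved that $N^s(U)$ agrees, up to a set of zero density, with a set containing the return times of a point in an $s$-step nilsystem. They asked whether the exceptional set can be removed. Alweiss \cite{Al} showed that it cannot, using a construction on an infinite-dimensional torus (see also Green \cite{Gr}).

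For nilsystems the outlook was different. Host, Kra and Maass \cite{HKM} proved that recurrence for rotations implies recurrence for nilsystems of every step. They also proved the analogue for $s$-recurrence in affine nilsystems, and proposed the following statement.

\begin{conj}[{\cite[Conjecture 5.4]{HKM}}]
Let $s\geq1$. A set of $s$-recurrence for $s$-step nilsystems is a set of $s$-recurrence for $s'$-step nilsystems for every $s'\geq s$.
\end{conj}

Donoso, Hern\'andez and Maass \cite{DHM} extended the case $s=1$ to $\Z^d$-Weyl systems. On the measurable side, Shalom \cite{Sh1} recently found a nilsystem whose multiple correlation sequences differ from the expected ones along a sparse set of times, and he described this error term in \cite{Sh2}. These results do not decide whether the exceptional times can destroy recurrence. We show that they can.

\begin{thmA}
For every $s\geq 30000$ there is a set $R\subseteq\N$ that is a set of $s$-recurrence for every minimal $s$-step nilsystem, but is not a set of $s$-recurrence for some minimal $(s+2)$-step nilsystem.
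\end{thmA}

Our construction is loosely related to the idea of \cite{DHM} that recurrence in a nilsystem is governed by the \emph{correlations}, that is, the ratios, between the coordinates of the elements of a set of recurrence. There, once the rational relations between the correlations have been removed, one small displacement of the base point suffices to approximate a whole fiber. We borrow the term, but our aim is the opposite. We give an integer $n$ many integer coordinates, and we prescribe exact rational correlations between them. These are chosen so that every displacement of the base point cancels in one direction of the fiber.

The main tool is the next result. Its terms are defined in Section~\ref{sec:prel}. Roughly, a form is a homogeneous integer-valued generalized polynomial, and $f^\sharp(t)$ is the ordinary polynomial that agrees with a form $f$ along a progression $y+tn$.

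\begin{thmB}
Let $\kappa=400$, let $v$ be a form of degree $w$, and let $i_1,\dots,i_p\in\{1,2,3\}$. There are forms $Z_1,\dots,Z_p$, of degrees $\kappa i_1w,\dots,\kappa i_pw$ and built from $v$ and $p+2$ new frequencies, with the following property. For all $c_1,\dots,c_p\in\Z$, $K\in\N$ and every box $I\subseteq\R^{p+2}$, there are $m\in\N$ and a box $I'\subseteq I$ such that, if the new frequencies lie in $I'$, the pair $(y,n)$ is admissible, and $v(n)=m^4z$ with $z\in\{1,\dots,K\}$, then
\[
\deg\big(Z_l^\sharp-c_l\,m^8\,W^{i_l}\big)\leq\kappa i_lw-3\qquad(1\leq l\leq p)
\]
for some $W\in\Q[t]$ of degree $\kappa w$ and leading coefficient $z^\kappa$.
\end{thmB}

Thus arbitrary correlations can be imposed on the three leading coefficients of the polynomials $Z_l^\sharp$, whatever the starting point $y$ is.

In Section~\ref{sec:torus} we construct a model set in $\Q^{24}$ that is recurrent for $s$-step nilsystems in a uniform way. In Section~\ref{sec:corr} we show how to transfer finite pieces of it to $\Z$, and we prove Theorem B. Section~\ref{sec:main} contains the proof of Theorem A.

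We have not tried to optimize the constant $30000$. Our argument says nothing about small values of $s$.

\section{Notation, terminology, and prerequisites}\label{sec:prel}

\subsection{Topological dynamical systems}
A system $(X,T)$ is a compact metric space with a homeomorphism. It is minimal if every orbit is dense. We write $N(x,U)=\{y\in\Z:T^yx\in U\}$. For $x\in\R$, let $[x]$ be the nearest integer (the smaller one in case of a tie), and put $\langle x\rangle=x-[x]$ and $\|x\|=|\langle x\rangle|$. A \emph{box} is a product of nonempty bounded open intervals.

\subsection{Nilsystems}\label{sec:nil}
An $s$-step nilsystem is a translation on $G/\Gamma$, where $G$ is an $s$-step nilpotent Lie group and $\Gamma$ is a discrete cocompact subgroup. We use the following standard facts (see \cite[Chapters 10 and 11]{HK}, \cite{Le} and \cite[Chapter 5]{CG}).
\begin{enumerate}
\item Every orbit closure in an $s$-step nilsystem is a minimal $s$-step nilsystem. Every minimal $s$-step nilsystem embeds in one for which $G$ is connected, simply connected and $s$-step nilpotent. After conjugating $\Gamma$, any given point may be taken to be the coset $\Gamma$.
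\item For connected and simply connected $G$, the lattice $\Gamma$ defines a rational structure on the Lie algebra, and the lower central series is rational. Lattices made of rational points are commensurable, and they meet every connected rational subgroup in a lattice. Up to isomorphism there are countably many such pairs $(G,\Gamma)$.
\end{enumerate}

\subsection{Generalized polynomials}
A \emph{form} is a function $\Z\to\Z$, given with a formula and a degree, that is obtained by the following rules.
\begin{itemize}
\item The identity $y$ is a form of degree $1$.
\item Let $P$ be a polynomial in finitely many forms, homogeneous of degree $w\geq1$ when each form is counted with its degree. If $P$ has integer coefficients, then $P$ is a form of degree $w$. If $P$ has real coefficients, then $[P]$ is a form of degree $w$, called a \emph{rounding}.
\end{itemize}
The real parameters in the formula are its \emph{frequencies}. The expressions $P$ above are generalized polynomials of degree at most $w$ in the sense of \cite{HSY}. So the next statement is a special case of \cite[Theorem B]{HSY}.

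\begin{teo}[Huang, Shao and Ye]\label{thm:HSY}
Let $P_1,\dots,P_k$ be real homogeneous polynomials in forms, of degrees between $1$ and $d$, and let $\delta_1,\dots,\delta_k>0$. Then $\{y\in\Z:\|P_i(y)\|<\delta_i\text{ for all }i\}$ contains $N(x,U)$ for some minimal $d$-step nilsystem, some point $x$ and some open neighborhood $U$ of $x$.
\end{teo}

Fix $s$. Choose $\delta_s\in(0,1/(2\,s!))$ so small that a real polynomial of degree at most $s$, bounded by $s!\,\delta_s$ on $\{0,\dots,s\}$, has all its coefficients in $(-1/2,1/2)$.

Let $\cF$ be a finite family of forms that contains every form used to build its members, and whose roundings have degree at most $s$. Put
\[
B(\cF)=\{y\in\Z:\|P(y)/s!\|<\delta_s\text{ for every rounding }[P]\in\cF\}.
\]
A pair $(y,n)$ is \emph{admissible} if $y+jn\in B(\cF)$ for $0\leq j\leq s$. In Theorem B, $\cF$ is any such family containing the forms $Z_l$.

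\begin{lema}\label{lem:prog}
Let $(y,n)$ be admissible. Define polynomials $f^\sharp\in\Z[t]$, for $f\in\cF$, as follows. The identity is sent to $y+tn$, the map $f\mapsto f^\sharp$ respects sums and products, and $[P]^\sharp$ is obtained from $P^\sharp$ by rounding each coefficient to the nearest integer.

If $f$ has degree $w$, then $\deg f^\sharp\leq w$, the coefficient of $t^w$ in $f^\sharp$ is $f(n)$, and $f^\sharp(j)=f(y+jn)$ for $0\leq j\leq s$.
\end{lema}

\begin{proof}
We argue by induction on the formula. Only the last assertion, for a rounding $[P]$, needs proof. The integers $[P(y+jn)]$, $0\leq j\leq s$, are multiples of $s!$. By Newton's formula, the polynomial $p$ of degree at most $s$ that interpolates them has integer coefficients. The polynomial $P^\sharp-p$ has degree at most $s$ and is bounded by $s!\,\delta_s$ on $\{0,\dots,s\}$. Its coefficients therefore lie in $(-1/2,1/2)$, and so $p=[P]^\sharp$.
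\end{proof}

\section{Recurrence along orbits of diagonal groups}\label{sec:torus}

In this section $G$ is a connected, simply connected, $s$-step nilpotent Lie group with a lattice $\Gamma$. The lower central series of its Lie algebra is $\mathfrak g=\mathfrak g_1\supseteq\mathfrak g_2\supseteq\cdots$.

\subsection{A compact space of polynomial maps}
Let $\cP$ be the group of maps $\Q^r\to G$ of the form
\[
g(x)=\exp\Big(\sum_{1\leq|\beta|\leq s}x^\beta g_\beta\Big),\qquad g_\beta\in\mathfrak g_{|\beta|}.
\]
It is a simply connected nilpotent Lie group. Its Lie algebra $\bigoplus_\beta x^\beta\mathfrak g_{|\beta|}$ has an obvious rational structure. Let $\cX=\varprojlim\cP/\Lambda$, where $\Lambda$ runs over the lattices made of rational points. This is a compact space in which $\cP$ has dense image. For a connected rational subgroup $H$, the closure of the image of $H$ is $\cX_H=\varprojlim H/(H\cap\Lambda)$.

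A rational homomorphism maps a sufficiently small lattice into any given one. Hence composition $g\mapsto g\circ L$ with a linear map $L$ of $\Q^r$ extends to a continuous map $\cX\to\cX$. Likewise, evaluation at $x\in\Q^r$ extends to a continuous map $\cX\to G/\Gamma$, which we write $g\mapsto g(x)$.

Let $\cT=\Q_{>0}^{\,p}$ act on $\Q^r$ by multiplying each coordinate by a Laurent monomial. Let $\cP^{\cT}$ be the subgroup of $\cP$ in which only $\cT$-invariant monomials $x^\beta$ occur. The induction over fibers in the next proof is similar to the one used for tori by Frantzikinakis, Host and Kra \cite[Section 2]{FHK}.

\begin{lema}\label{lem:fixed}
Every nonempty closed $\cT$-invariant subset of $\cX$ meets $\cX_{\cP^{\cT}}$.
\end{lema}

\begin{proof}
For each monomial $x^\beta$ that is not invariant, choose a rational basis of $x^\beta\mathfrak g_{|\beta|}$. List all these vectors as $e_1,\dots,e_k$, in order of nondecreasing $|\beta|$. Let $\mathfrak h_i$ be spanned by the Lie algebra of $\cP^{\cT}$ and $e_{i+1},\dots,e_k$.

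Brackets of invariant elements are invariant, and brackets raise the degree, so $[\mathfrak h_{i-1},\mathfrak h_{i-1}]\subseteq\mathfrak h_i$. We obtain rational $\cT$-invariant subgroups $\cP=H_0\supset\dots\supset H_k=\cP^{\cT}$. The coefficient of $e_i$ in $\log g$ is a homomorphism $\phi\colon H_{i-1}\to\R$ with kernel $H_i$. It satisfies $\phi(g\circ\theta)=\chi(\theta)\phi(g)$ for $\theta\in\cT$, where $\chi$ is a nontrivial Laurent monomial.

The homomorphism $\phi$ induces a continuous map from $\cX_{H_{i-1}}$ to the solenoid $\varprojlim\R/\phi(H_{i-1}\cap\Lambda)$. The fiber over $0$ is $\cX_{H_i}$. For some $e\geq1$, the values of $\chi$ include all the powers $l^e$ with $l\in\N$. Since $\inf_{l\in\N}\|l^e\alpha\|=0$ for every real $\alpha$, every orbit in the solenoid has $0$ in its closure. Therefore a nonempty closed invariant subset of $\cX_{H_{i-1}}$ meets $\cX_{H_i}$. The intersection is again closed and invariant, and we conclude by induction.
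\end{proof}

\subsection{The model set}\label{sec:model}
From now on $s\geq30000$ and $\kappa=400$. We use the set of ten indices
\[
\cJ=\{D,H,Y,Z\}\cup\{ij: i\in\{0,3\},\ j\in\{0,1,2\}\},
\]
with the weights $w_D=w_Z=22$, $w_Y=23$, $w_H=401$ and $w_{ij}=s-18400$. All weights are at least $22$, and
\begin{equation}\label{eq:weights}
w_H+\kappa w_Z=\kappa w_Y+1,\qquad w_{ij}+2\kappa w_Y=s,\qquad 3\kappa w_D\leq s.
\end{equation}

Let $\cT=\Q_{>0}^{14}$, with elements $\theta=(\tau,\lambda,z,a,(d'_e)_{e\in\cJ})$. Define the following Laurent monomials in $\theta$:
\begin{gather*}
u_0=\tau,\qquad u_1=\tau^{-s-1},\qquad u_2=\tau^{-s},\qquad u_3=1,\\
\nu_D=\tau^{22},\quad \nu_Y=\lambda,\quad \nu_Z=z,\quad \nu_H=(\lambda/z)^\kappa,\quad \nu_{ij}=\frac1{u_iu_j\lambda^{2\kappa}},\qquad
d_e=\frac{\nu_e}{a\,(d'_e)^{w_e-2}}.
\end{gather*}
The \emph{model set} consists of the points
\[
x(\theta)=\big(u_0,u_1,u_2,a,(d_e)_{e\in\cJ},(d'_e)_{e\in\cJ}\big)\in\Q^{24},
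\]
and we use the same letters for the coordinates of $\Q^{24}$. The element $\theta$ acts on $\Q^{24}$ by coordinatewise multiplication by $x(\theta)$. Let $\cT_0$ be the subgroup $\{\tau=1\}$. Let $\pi\colon\Q^{24}\to\Q^{24}$ be the map that replaces the coordinates $d_H$ and $d_Z$ by $0$.

\begin{lema}\label{lem:mon}
A nonconstant $\cT_0$-invariant monomial on $\Q^{24}$ of degree at most $s$ does not involve $d_H$ or $d_Z$, and is not $\cT$-invariant.
\end{lema}

\begin{proof}
Invariance under the parameters $a$ and $d'_e$ forces the monomial to be
\[
u_0^{k_0}u_1^{k_1}u_2^{k_2}\prod_{e\in\cJ}\big(a\,d_e(d'_e)^{w_e-2}\big)^{n_e}.
\]
Put $n_*=\sum n_{ij}$. Invariance under $z$ and $\lambda$ gives $n_Z=\kappa n_H$ and $n_Y+\kappa n_H=2\kappa n_*$. By \eqref{eq:weights}, the degree is
\[
k_0+k_1+k_2+22n_D+s\,n_*+n_H.
\]

If $n_*=0$, then $n_Y=n_H=n_Z=0$. The exponent of $\tau$ is $k_0+22n_D-(s+1)k_1-sk_2$. It can vanish for a nonconstant monomial only if $k_1+k_2\geq1$, and then the degree exceeds $s$.

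If $n_*\geq1$, then $n_*=1$, and $k_0,k_1,k_2,n_D,n_H,n_Z$ all vanish. The monomial is multiplied by $(u_iu_j)^{-1}$ for some $ij\in\cJ$. The exponent of $\tau$ is then one of $-2,-1,s-1,s,s+1$, and so is not zero.
\end{proof}

The next proposition says that the model set stays recurrent even if the coordinates $d_H$ and $d_Z$ are rescaled in a way that depends arbitrarily on $\tau$.

\begin{prop}\label{prop:rec}
Let $U$ be an open neighborhood of $\Gamma$ in $G/\Gamma$. There is a finite set $\Omega\subseteq\cT$ with the following property. If $(g_\tau)_{\tau\in\Q_{>0}}$ is a family in $\cX$ such that $g_\tau\circ\pi$ does not depend on $\tau$, then $g_\tau(x(\theta))\in U$ for some $\theta=(\tau,\dots)\in\Omega$.
\end{prop}

\begin{proof}
These families form a compact subset of $\cX^{\Q_{>0}}$, and for each $\theta$ the conclusion is an open condition. So it is enough to find some $\theta\in\cT$ for a given family.

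Put $\cX_0=\cX_{\cP^{\cT_0}}$. The group $\cT_0$ acts trivially on $\cX_0$. By Lemma~\ref{lem:mon}, $h\circ\pi=h$ for all $h\in\cX_0$, and $\cP^{\cT}$ is trivial.

Let $b=g_\tau\circ\pi$. By Lemma~\ref{lem:fixed}, the closure of the $\cT_0$-orbit of $b$ contains a point $b_*\in\cX_0$. By the same lemma, the closure of the $\cT$-orbit of $b_*$ contains the identity. Hence there is $\theta_1=(\tau,1,\dots,1)$ with $b_*(x(\theta_1))\in U$.

Fix this $\tau$. Consider the points $h$ in the closure of the $\cT_0$-orbit of $g_\tau$ that satisfy $h\circ\pi=b_*$. They form a closed $\cT_0$-invariant set. It is nonempty, because $\pi$ commutes with $\cT_0$ and $\cX$ is compact. By Lemma~\ref{lem:fixed} it contains some $h\in\cX_0$, and then $h=h\circ\pi=b_*$. Thus $b_*$ lies in the closure of the $\cT_0$-orbit of $g_\tau$. It follows that $g_\tau(x(\theta_0\theta_1))\in U$ for some $\theta_0\in\cT_0$.
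\end{proof}

\section{Correlations between coordinates}\label{sec:corr}

\subsection{Prescribing coordinates}
We begin with an explicit way to obtain independent fractional parts.

\begin{lema}\label{lem:lattice}
Let $\alpha^0\in\Q^r$ and $Q,L\in\N$, with $Q\alpha^0\in\Z^r$. For $1\leq j\leq r$ put
\[
p_j=L+j,\qquad \alpha^1_j=\alpha^0_j+\frac1{Qp_j},\qquad q_j=\frac{Qp_1\cdots p_r}{p_j},\qquad h_j=\prod_{l\neq j}(l-j).
\]
Then $q_j\alpha^1_l\in\Z$ for $l\neq j$, and $q_j\alpha^1_j\in h_j/p_j+\Z$.
\end{lema}

\begin{proof}
Modulo $1$ we have $q_j\alpha^1_l=p_1\cdots p_r/(p_jp_l)$, and $\prod_{l\neq j}p_l\equiv h_j\pmod{p_j}$.
\end{proof}

Given twenty frequencies $\omega=(\omega_e,\omega'_e)_{e\in\cJ}$, define the forms
\begin{equation}\label{eq:v}
v_e(y)=\big[\,y\,\langle\omega_ey\rangle\,\langle\omega'_ey\rangle^{w_e-2}\big],\qquad e\in\cJ.
\end{equation}
The form $v_e$ has degree $w_e$.

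\begin{prop}\label{prop:program}
Let $\omega^0$ be a rational point of a box $I\subseteq\R^{20}$, let $Q\in\N$ satisfy $Q\omega^0\in\Z^{20}$, and let $J_e>0$ for $e\in\cJ$. Let $S$ be a finite set of tuples $(n_0,a,(d_e),(d'_e))$ of positive integers such that $n_0\omega^0\in\Z^{20}$ and $J_e\,a\,d_e(d'_e)^{w_e-2}\in\Z$ for all $e$.

Then there are $q,q_e,q'_e\in Q\Z$ and a box $I'\subseteq I$ such that, for every $\omega\in I'$ and every tuple in $S$, the integer
\[
n=n_0+qa+\sum_{e\in\cJ}(q_ed_e+q'_ed'_e)
\]
is positive and satisfies $v_e(n)=J_e\,a\,d_e(d'_e)^{w_e-2}$ for all $e$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:lattice} to $\omega^0$ with $r=20$, and let $L\to\infty$. The resulting point $\omega^1$ tends to $\omega^0$. Put $q=Qp_1\cdots p_{20}$ and $\rho_e=(J_e/q)^{1/(w_e-1)}$. Since $w_e-1>20$, we have $\rho_e\to0$ and $L\rho_e\to\infty$.

If $\omega_e$ is the $j$-th frequency, take $q_e=[\rho_ep_j/h_j]\,q/p_j$. Define $q'_e$ in the same way from $\omega'_e$. All these integers are $o(q)$, so $n=qa(1+o(1))$. By Lemma~\ref{lem:lattice}, for large $L$,
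\[
\langle\omega^1_en\rangle=\frac{[\rho_ep_j/h_j]\,h_j}{p_j}\,d_e+\frac{n_0}{Qp_j}=\rho_ed_e(1+o(1)).
\]
Similarly, the frequency paired with $\omega_e^1$ gives $\rho_ed'_e(1+o(1))$. Hence, for $\omega=\omega^1$, the expression inside the brackets in \eqref{eq:v} tends to the integer $J_ea\,d_e(d'_e)^{w_e-2}$. Fix a large $L$, and let $I'$ be a small enough box around $\omega^1$.
\end{proof}

\subsection{Persistent correlations}
We now prove Theorem B. The first part of the proof produces a form $Q$ such that the three leading coefficients of $Q^\sharp$ are bounded independently of the starting point $y$. The second part multiplies a power of $Q$ by prescribed constants.

\begin{proof}[Proof of Theorem B]
The new frequencies are $\alpha,\alpha',\beta_1,\dots,\beta_p$. For $j\geq1$ define the following forms of degree $(j+1)w$:
\[
A_j=-\sum_{k=0}^j(-1)^k\binom jk v^{j-k}[\alpha v^{k+1}],\qquad
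B_j=-\sum_{k=0}^j(-1)^k\binom jk v^{j-k}[\alpha' v^{k+1}].
\]
With $k_l=20\,i_l$, put
\[
Q=A_4^2-8A_3\,(vA_4-B_2^2),\qquad Z_l=\big[\beta_lQ^{2k_l}-Q^{k_l}[\beta_lQ^{k_l}]\big].
\]
The form $Q$ has degree $10w$, so $Z_l$ has degree $400\,i_lw$.

Choose a rational point $(\alpha^0,\alpha'^0,\beta^0_1,\dots,\beta^0_p)$ in $I$, and let $m$ be a large multiple of its denominators. The box $I'$ will be a small enough neighborhood of the point
\[
\alpha=\alpha^0-m^{-18},\qquad \alpha'=\alpha'^0+m^{-9},\qquad \beta_l=\beta_l^0+c_l\,m^{8-8k_l}.
\]
Implied constants below depend only on $K$. For a form $f$ of degree $d$, write
\[
\hat f=\eps^df^\sharp(1/\eps)\in\Z[\eps].
\]
By Lemma~\ref{lem:prog}, the constant term of $\hat f$ is $f(n)$.

\smallskip
\emph{Step 1: the values at $n$.}
We have $v(n)=m^4z$ with $z\leq K$. At $n$, therefore,
\begin{align*}
[\alpha v^k]&=\alpha^0v^k\quad(k\leq4), & [\alpha v^5]&=\alpha^0v^5-m^2z^5,\\
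[\alpha' v^k]&=\alpha'^0v^k\quad(k\leq2), & [\alpha' v^3]&=\alpha'^0v^3+m^3z^3.
\end{align*}
The alternating sum of the binomial coefficients is zero, so $A_4(n)=m^2z^5$ and $B_2(n)=-m^3z^3$. Moreover,
\begin{equation}\label{eq:vanish}
A_2(n)=A_3(n)=B_1(n)=(vA_4-B_2^2)(n)=0,\qquad Q(n)=m^4z^{10}.
\end{equation}

\smallskip
\emph{Step 2: the first three coefficients of $\hat Q$ are $O(m^{32})$.}
Let $\sigma_k=\alpha\hat v^k-\widehat{[\alpha v^k]}\in\R[\eps]$. Its coefficients are at most $1/2$ in absolute value. For a new variable $\xi$ put
\[
\mathsf A_j(\xi)=\sum_{k=0}^j(-1)^k\binom jk\xi^{j-k}\sigma_{k+1}\in\R[\eps,\xi],\qquad j\leq4.
\]
Define $\mathsf B_j(\xi)$, for $j\leq 2$, in the same way from $\alpha'$, and put
\[
\mathsf Q(\xi)=\mathsf A_4^2-8\mathsf A_3(\xi\mathsf A_4-\mathsf B_2^2).
\]
For $j\geq1$ we have $\mathsf A_j(\hat v)=\hat A_j$ and $\mathsf B_j(\hat v)=\hat B_j$. Hence $\mathsf Q(\hat v)=\hat Q$. Since $\partial_\xi\mathsf A_j=j\mathsf A_{j-1}$ and $\partial_\xi\mathsf B_j=j\mathsf B_{j-1}$, we get
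\[
\partial_\xi\mathsf Q=-24\,\mathsf A_2\,(\xi\mathsf A_4-\mathsf B_2^2)-32\,\mathsf A_3\,(\xi\mathsf A_3-\mathsf B_1\mathsf B_2).
\]

Let $\mathfrak a$ be the ideal generated by $\eps$ and $\xi-v(n)$. By \eqref{eq:vanish}, the polynomials $\mathsf A_2$, $\mathsf A_3$, $\mathsf B_1$ and $\xi\mathsf A_4-\mathsf B_2^2$ lie in $\mathfrak a$. So $\partial_\xi\mathsf Q\in\mathfrak a^2$, and therefore $\mathsf Q(\xi)-\mathsf Q(v(n))\in\mathfrak a^3$. Substituting $\xi=\hat v$ gives
\[
\hat Q\equiv\mathsf Q(v(n))\pmod{\eps^3}.
\]
The polynomial $\mathsf Q$ has degree at most $8$ in $\xi$, and its coefficients of order at most $2$ in $\eps$ are bounded by an absolute constant. As $v(n)=O(m^4)$, the claim follows.

\smallskip
\emph{Step 3: the correlations.}
Fix $l$, and drop it from the notation. By \eqref{eq:vanish} and Step 2, the first three coefficients of $\hat Q^k$ are multiples of $m^{4k-8}$ and have size $O(m^{4k+56})$. Multiplied by $\beta^0$, they give integers. Multiplied by $\beta-\beta^0$, they give numbers of size $O((|c|+1)m^{64-4k})$, which is less than $1/2$ for large $m$ because $k\geq20$. Hence
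\[
\widehat{[\beta Q^k]}\equiv\beta^0\hat Q^k,\qquad
\beta\hat Q^{2k}-\hat Q^k\,\widehat{[\beta Q^k]}\equiv(\beta-\beta^0)\,\hat Q^{2k}\pmod{\eps^3}.
\]
The first three coefficients of $\hat Q^{2k}$ are multiples of $m^{8k-8}$, and they are bounded in terms of $m$ and $K$. If $I'$ is small enough, rounding therefore gives
\[
\hat Z\equiv c\,m^{8-8k}\hat Q^{2k}=c\,m^8\,(\hat Q/m^4)^{2k}\pmod{\eps^3}.
\]
This is the assertion, with $W=(Q^\sharp/m^4)^{40}$.
\end{proof}

\section{The counterexample}\label{sec:main}

\subsection{The set to be avoided}
Besides the ten forms $v_e$ of \eqref{eq:v}, we use four forms of degree $1$:
\[
M_i(y)=[\eta_iy]\quad(i=0,1,2),\qquad M_3(y)=y.
\]
Put $P=\kappa w_D$. We apply Theorem B three times, with disjoint sets of new frequencies.
\begin{itemize}
\item From $v_Z$ we build forms $Z_0,\dots,Z_3$ of degree $\kappa w_Z$.
\item From $v_Y$ we build forms $Y_{ik}$ ($0\leq i\leq2$, $0\leq k\leq3$) and $Y_3$, of degree $\kappa w_Y$.
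\item From $v_D$ we build forms $D_{i,\mathbf r}$ of degree $iP$. Here $i\in\{1,2,3\}$, and $\mathbf r\in\Z_{\geq0}^4$ satisfies $|\mathbf r|+iP\in\{s+1,s+2\}$.
\end{itemize}
Let $(b_0,b_1,b_2)=(1,\,s+1,\,-s-2)$, so that $b_0+b_1+b_2=0$. Define
\[
L_i=\sum_{k=0}^3Y_{ik}M_k-v_HZ_i\quad(0\leq i\leq2),\qquad L_3=Y_3-v_HZ_3,
\]
and
\begin{equation}\label{eq:F}
F=\sum_{i,\mathbf r}D_{i,\mathbf r}M^{\mathbf r}-s\sum_{j=0}^2b_j\,(v_{0j}L_0-v_{3j}L_3)\,L_j.
\end{equation}
By \eqref{eq:weights}, $F=F_{s+1}+F_{s+2}$, where $F_d$ is a form of degree $d$. Let $\cF$ consist of these two forms and all the forms used to build them. Again by \eqref{eq:weights}, all the roundings in $\cF$ have degree at most $s$.

We need one fact about interpolation. Put $\xi=t-s/2$. By symmetry,
\[
\prod_{j=0}^s(t-j)=\xi^{s+1}-\varsigma\,\xi^{s-1}+\cdots,\qquad \varsigma=\frac12\sum_{j=0}^s\Big(j-\frac s2\Big)^2>0.
\]
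Let $d\in\{s+1,s+2\}$, and divide $p(t)=p_0\xi^d+p_1\xi^{d-1}+p_2\xi^{d-2}+\cdots$ by this product. The coefficient of $\xi^{d-2}$ in the remainder is $p_2+\varsigma p_0$. By Lagrange interpolation, there are $A\in\N$ and integers $e_{d,j}$, depending only on $s$, such that
\begin{equation}\label{eq:interp}
A\,(p_2+\varsigma p_0)=\sum_{j=0}^se_{d,j}\,p(j).
\end{equation}
With one last frequency $\gamma$ and $\delta=(4\sum_{d,j}|e_{d,j}|)^{-1}$, put
\[
B=\{y\in B(\cF):\|\gamma F_{s+1}(y)\|<\delta\text{ and }\|\gamma F_{s+2}(y)\|<\delta\}.
\]
This set depends on the vector of all the frequencies, which is still to be chosen.

\subsection{Pivotal lemma}
We show that any finite piece of the model set can be placed in $\N$, away from the common differences of progressions in $B$. The polynomial behind \eqref{eq:F} is
\[
f(X_0,X_1,X_2)=s\,X_0^{s+1}X_1-(s+2)\,X_0^sX_2.
\]
For $u_0,u_1,u_2$ as in Section~\ref{sec:model}, both monomials of $f$ take the value $1$. A direct expansion gives
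\begin{equation}\label{eq:f}
f\big(u_0(1+\eps\mu_0),u_1(1+\eps\mu_1),u_2(1+\eps\mu_2)\big)=-2+(\cdots)\,\eps+s\mu_0\sum_{j=0}^2b_j\mu_j\;\eps^2+O(\eps^3).
\end{equation}

\begin{lema}\label{lem:pivot}
Let $\Omega\subseteq\cT$ be finite and let $\cI$ be a box of frequencies. There are a box $\cI'$, with closure contained in $\cI$, and linear maps $\Lambda_\tau\colon\Q^{24}\to\Q$, $\tau\in\Q_{>0}$, such that:
\begin{enumerate}
\item $\Lambda_\tau\circ\pi$ does not depend on $\tau$;
\item for each $\theta=(\tau,\dots)\in\Omega$, the number $n=\Lambda_\tau(x(\theta))$ is a positive integer;
\item for these $n$ and all frequencies in $\cI'$, there is no $y\in\Z$ with $y,y+n,\dots,y+sn\in B$.
\end{enumerate}
\end{lema}

\begin{proof}
Start from a box whose closure is contained in $\cI$. We shrink it one group of frequencies at a time. Choose $E\in\N$ such that $Ex(\theta)$, $E\lambda$, $Ez$ and $E\tau^{22}$ are integral for all $\theta\in\Omega$. Let $K$ be an upper bound for all these integers. It is the value of $K$ used in every application of Theorem B below.

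\smallskip
\emph{Step 1: the coordinates $u_i$.}
Choose rational points $\eta^0$ and $\omega^0$ in the boxes for $\eta$ and $\omega$. Apply Lemma~\ref{lem:lattice} to $\eta^0$, with $Q$ a common denominator of $\eta^0$ and $\omega^0$, and with $L$ large. After reindexing, we get a point $\eta^1$ in the box for $\eta$ and numbers $p_i,q_i,h_i$ for $i=0,1,2$, with $K|h_i|/p_i<1/4$. Define the rational linear functions
\[
\ell_i(M)=\frac{p_i}{Eh_i}\,(\eta^1_iM_3-M_i),\qquad i=0,1,2.
\]
Let $Q_1$ be a common denominator of $\eta^1$ and $\omega^0$. For $\theta\in\Omega$ put $n_0(\theta)=\sum_{i=0}^2q_iEu_i$. Then $n_0(\theta)\,\omega^0$ is integral. If $n\equiv n_0(\theta)\pmod{Q_1}$ and $\eta$ is close enough to $\eta^1$ in terms of $n$, then
\begin{equation}\label{eq:ell}
\ell_i(M(n))=u_i,\qquad i=0,1,2.
\end{equation}

\smallskip
\emph{Step 2: the forms $Z_i$.}
Go through the finitely many values of $\tau$ that occur in $\Omega$. For each one, apply Theorem B to $Z_0,\dots,Z_3$, with the integers $Eu_0,\dots,Eu_3$, inside the box produced by the previous application. This gives integers $m_\tau$ and one box in which all the conclusions hold. Put $m_*=\prod_\tau m_\tau^8$.

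\smallskip
\emph{Step 3: the forms $Y_{ik}$ and $Y_3$.}
Choose $C\in\N$ such that the functions $C\ell_i$ have integer coefficients and $C\nu_H/(Em_*)\in\Z$ on $\Omega$. Apply Theorem B, assigning to $Y_{ik}$ the coefficient of $M_k$ in $C\ell_i$, and to $Y_3$ the integer $C$. This gives an integer $m_Y$. Put $\mathsf y=Cm_Y^8(E\lambda)^\kappa$.

\smallskip
\emph{Step 4: the forms $D_{i,\mathbf r}$ and the frequency $\gamma$.}
Since $3P\leq s$, each of the expressions
\[
\Phi_i(M)=(-1)^{i+1}\binom3i\,\frac{f(\ell_0,\ell_1,\ell_2)}{(E^\kappa\ell_0^P)^i},\qquad i=1,2,3,
\]
is a rational polynomial in $M$. Its homogeneous parts have degrees $s+1-iP$ and $s+2-iP$. Choose a large $C'\in\N$ such that the polynomials $C'\Phi_i$ have integer coefficients and $C'/(u_iu_j\mathsf y^2)\in\Z$ on $\Omega$ for all $ij\in\cJ$. Apply Theorem B, assigning to $D_{i,\mathbf r}$ the coefficient of $M^{\mathbf r}$ in $C'\Phi_i$. This gives an integer $m_D$. Put $\Delta=C'm_D^8$. As $C'$ is large, we can shrink the interval for $\gamma$ so that
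\begin{equation}\label{eq:gamma}
\|2A\varsigma\Delta\gamma\|>1/4.
\end{equation}

\smallskip
\emph{Step 5: the integers $n$.}
For $\theta\in\Omega$ we want an integer $n\equiv n_0(\theta)\pmod{Q_1}$ with
\begin{equation}\label{eq:targets}
\begin{gathered}
v_D(n)=m_D^4E\tau^{22},\qquad v_Y(n)=m_Y^4E\lambda,\qquad v_Z(n)=m_\tau^4Ez,\\
v_H(n)=\frac{\mathsf y}{Em_\tau^8(Ez)^\kappa},\qquad v_{ij}(n)=\frac{\Delta}{u_iu_j\mathsf y^2}.
\end{gathered}
\end{equation}
By the choice of $C$ and $C'$, these values are positive integers.

Let $S_\tau$ be the diagonal map of $\Q^{24}$ that multiplies $d_Z$ by $Em_\tau^4$, multiplies $d_H$ by $Em_*/m_\tau^8$, and multiplies every other coordinate by $E$. For values of $\tau$ that do not occur in $\Omega$, take $m_\tau=1$. The vector $S_\tau x(\theta)$ has positive integer coordinates. At this vector, the monomial $a\,d_e(d'_e)^{w_e-2}$ equals $E^{w_e}\nu_e$, multiplied by $m_\tau^4$ if $e=Z$ and by $m_*/m_\tau^8$ if $e=H$. So the value prescribed for $v_e(n)$ is $J_e$ times this monomial, for some $J_e>0$ that does not depend on $\theta$.

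Apply Proposition~\ref{prop:program} with $Q=Q_1$ and with $n_0=n_0(\theta)$. Let
\[
\Lambda=\sum_{i=0}^2q_iu_i+qa+\sum_{e\in\cJ}(q_ed_e+q'_ed'_e),\qquad \Lambda_\tau=\Lambda\circ S_\tau,
\]
where the letters $u_i,a,d_e,d_e'$ now denote the coordinates of $\Q^{24}$. Then (1) and (2) hold, and $n=\Lambda_\tau(x(\theta))$ satisfies \eqref{eq:targets}. Finally, shrink the box for $\eta$ around $\eta^1$ so that \eqref{eq:ell} holds for these finitely many $n$. This defines $\cI'$.

\smallskip
\emph{Step 6: proof of (3).}
Suppose that $y+jn\in B$ for $0\leq j\leq s$. Then $(y,n)$ is admissible. For a form $g\in\cF$ of degree $d$ put
\[
\tilde g=\eps^d\,g^\sharp\Big(\frac1\eps+\frac s2\Big)\in\Q[\eps].
\]
This operation respects products, and sums of forms of equal degree. The constant term of $\tilde g$ is $g(n)$. We extend it additively to $L_3$ and $F$, and we work in $\Q[[\eps]]$ modulo $\eps^3$.

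By \eqref{eq:targets}, Theorem B applies to all three families of forms. Its conclusion is unchanged by a translation of $t$. So there are series $W_Z,W_Y,W_D$, with constant terms $(Ez)^\kappa$, $(E\lambda)^\kappa$ and $E^\kappa\tau^P$ respectively, such that
\begin{gather*}
\tilde Z_i\equiv Eu_i\,m_\tau^8W_Z,\qquad
\tilde Y_3\equiv Cm_Y^8W_Y,\qquad
\sum_k\tilde Y_{ik}\tilde M_k\equiv Cm_Y^8W_Y\,\ell_i(\tilde M),\\
\sum_{\mathbf r}\tilde D_{i,\mathbf r}\tilde M^{\mathbf r}\equiv\Delta\,W_D^{\,i}\,\Phi_i(\tilde M).
\end{gather*}
The $\tilde M_k$ have degree at most $1$ in $\eps$. By \eqref{eq:ell}, we therefore have exactly $\ell_i(\tilde M)=u_i(1+\eps\mu_i)$, for some rational numbers $\mu_0,\mu_1,\mu_2$. Put $\mu_3=0$.

Consider the first sum in \eqref{eq:F}. The series $\varrho=W_D/(E^\kappa\ell_0(\tilde M)^P)$ has constant term $1$. Hence
\[
\sum_{i,\mathbf r}\tilde D_{i,\mathbf r}\tilde M^{\mathbf r}\equiv\Delta\,f(\ell(\tilde M))\,\big(1-(1-\varrho)^3\big)\equiv\Delta\,f(\ell(\tilde M)).
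\]
By \eqref{eq:f}, its constant term is $-2\Delta$ and its coefficient of $\eps^2$ is $s\Delta\mu_0\sum_jb_j\mu_j$.

Now consider the second sum. By \eqref{eq:targets}, the series
\[
\zeta=\frac{\tilde v_H\,Em_\tau^8W_Z}{Cm_Y^8W_Y}
\]
has the form $1+\eps\mu+\cdots$. For $0\leq i\leq3$ we get
\[
\tilde L_i\equiv Cm_Y^8W_Y\,u_i\,(1+\eps\mu_i-\zeta)=\eps\,\mathsf y\,u_i\,(\mu_i-\mu)+O(\eps^2).
\]
Using \eqref{eq:targets} once more,
\[
\tilde v_{ij}\tilde L_i\tilde L_j\equiv\Delta\,(\mu_i-\mu)(\mu_j-\mu)\,\eps^2.
\]
Since $\mu_3=0$ and $\sum_jb_j=0$, it follows that
\[
s\sum_jb_j(\tilde v_{0j}\tilde L_0-\tilde v_{3j}\tilde L_3)\tilde L_j\equiv s\Delta\mu_0\sum_jb_j(\mu_j-\mu)\,\eps^2=s\Delta\mu_0\sum_jb_j\mu_j\,\eps^2.
\]

Thus $\tilde F=\tilde F_{s+1}+\tilde F_{s+2}$ has constant term $-2\Delta$, and its coefficient of $\eps^2$ is zero. Apply \eqref{eq:interp} to $F_{s+1}^\sharp$ and $F_{s+2}^\sharp$, and add the two identities. By Lemma~\ref{lem:prog},
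\[
\sum_{d=s+1}^{s+2}\ \sum_{j=0}^se_{d,j}\,F_d(y+jn)=-2A\varsigma\Delta.
\]
Multiplying by $\gamma$ and using the definition of $B$, we find $\|2A\varsigma\Delta\gamma\|\leq1/4$. This contradicts \eqref{eq:gamma}.
\end{proof}

\subsection{The main theorem}
We recall the statement.

\begin{thmA}
For every $s\geq 30000$ there is a set $R\subseteq\N$ that is a set of $s$-recurrence for every minimal $s$-step nilsystem, but is not a set of $s$-recurrence for some minimal $(s+2)$-step nilsystem.
\end{thmA}

\begin{proof}
Enumerate the pairs $(G_k/\Gamma_k,U_k)$, $k\in\N$, in which $G_k$ is connected, simply connected and $s$-step nilpotent, $\Gamma_k$ is a lattice, and $U_k$ belongs to a countable basis of open neighborhoods of the coset $\Gamma_k$. This is possible by Section~\ref{sec:nil}. Let $\Omega_k$ be the finite set given by Proposition~\ref{prop:rec}.

Starting from any box $\cI_0$, apply Lemma~\ref{lem:pivot} to $\Omega_k$ and $\cI_{k-1}$ to obtain a box $\cI_k$ and linear maps $\Lambda^{(k)}_\tau$. The closure of $\cI_k$ lies in $\cI_{k-1}$, so we can fix the frequencies in $\bigcap_k\cI_k$. This determines $B$. Put
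\[
R=\big\{\Lambda^{(k)}_\tau(x(\theta)):k\in\N,\ \theta=(\tau,\dots)\in\Omega_k\big\}\subseteq\N.
\]

We first prove recurrence for $s$-step nilsystems. Let $g\in G_k$. The maps
\[
g_\tau(x)=\exp\big(\Lambda^{(k)}_\tau(x)\log g\big)
\]
belong to the group $\cP$ associated with $G_k$, and $g_\tau\circ\pi$ does not depend on $\tau$. By Proposition~\ref{prop:rec}, there is $n\in R$ with $g^n\Gamma_k\in U_k$. By Section~\ref{sec:nil}, it follows that every point of every $s$-step nilsystem returns to each of its neighborhoods at some time in $R$.

Let $(X,T)$ be a minimal $s$-step nilsystem, let $U\subseteq X$ be open, and let $x\in U$. Apply the previous statement to the point $(x,\dots,x)$ of the $s$-step nilsystem $(X^s,T\times T^2\times\dots\times T^s)$. We obtain $n\in R$ with $T^{jn}x\in U$ for $0\leq j\leq s$. Hence $R\cap N^s(U)\neq\emptyset$.

For the second assertion, Theorem~\ref{thm:HSY} gives a minimal $(s+2)$-step nilsystem $(X,T)$, a point $x$ and an open neighborhood $U$ of $x$ with $N(x,U)\subseteq B$. Suppose that $n\in R\cap N^s(U)$. By minimality, the nonempty open set $U\cap T^{-n}U\cap\dots\cap T^{-sn}U$ contains $T^yx$ for some $y\in\Z$. Then $y,y+n,\dots,y+sn\in B$, which contradicts Lemma~\ref{lem:pivot}. So $R\cap N^s(U)=\emptyset$.
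\end{proof}

\begin{obs}
The proof shows that the last set $N^s(U)$ does not contain the positive return times of any point to any of its neighborhoods in an $s$-step nilsystem. So the exceptional set in the theorem of Huang, Shao and Ye cannot be removed even when $(X,T)$ is a nilsystem. Taking $R\times\{0\}^{d-1}$, and letting the other generators act trivially, gives the same counterexample for $\Z^d$-actions for every $d$.
\end{obs}

\end{document}
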